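\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bfG}{{\mathbf G}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tf}{\widetilde{f}}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\oH}{\overline{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title[Arithmeticity of local systems]
{Arithmeticity of local systems\\
with many algebraic correspondences}
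\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a local system with simple adjoint monodromy group on
a complex variety comes from a Shimura variety if the correspondences
preserving it have no common nonconstant invariant function.
The correspondences may be ramified, and the monodromy is not assumed
to be discrete.
On curves the result extends to irregular connections.
It follows that a Schwarzian equation without Liouvillian solutions
has infinitely many modular equations only if it comes from an
arithmetic Fuchsian group.
\end{abstract}
\maketitle

\centerline{\bf Introduction}

\bigskip\noindent
By a theorem of Margulis [19], an irreducible lattice in a semisimple
Lie group is arithmetic if it has infinite index in its commensurator.
Thus a hyperbolic curve with infinitely many finite \'etale
self-correspondences is a Shimura curve, see [18], [20].
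Casale, Freitag and Nagloo [7] used this to show that the Schwarzian
equation uniformizing a Fuchsian group of genus zero has infinitely
many modular equations exactly when the group is arithmetic.
As Freitag and Scanlon [13] had found for the $j$-function, such
equations define geometrically trivial strongly minimal sets which are
not $\omega$-categorical, and it has been asked whether arithmetic
Fuchsian groups are the only source of such sets, see [7], [23].
Even among Schwarzian equations the answer seems to have been known
only in special cases ([3], [7]).
Margulis' theorem does not apply, since the monodromy can be
nondiscrete, the correspondences ramified, and the singularities
irregular.
We answer the question for all Schwarzian equations, as a consequence
of an arithmeticity theorem which holds in any dimension.

Let $X$ be a smooth connected quasi-projective complex variety.
Let $\fg$ be a simple complex Lie algebra with adjoint group $G$, and
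$E$ the local system of Lie algebras attached to a representation
$\rho:\pi_1(X)\to G$ with Zariski dense image.
A {\it symmetry} of $E$ is a pair of \'etale morphisms $f,g:Z\to X$
from a connected variety such that $f^*E\simeq g^*E$ as local systems
of Lie algebras.
The morphisms need not be finite, so that ramified correspondences are
allowed after shrinking $Z$.
A rational function $\psi$ on $X$ is {\it invariant} if
$f^*\psi=g^*\psi$ for every symmetry.

The basic examples are the following.
Let $\fg_F$ be an absolutely simple Lie algebra over a totally real
field $F$, and put $\bfG=\Res_{F/\bQ}\Aut(\fg_F)^0$.
Assume that the symmetric space $D$ of $\bfG(\bR)$ is Hermitian, and
let $\Gamma\subset\bfG(\bQ)^+$ be a torsion-free arithmetic subgroup.
Each embedding $\tau:F\to\bC$ gives a local system on
$\Gamma\backslash D$ with fiber $\fg_F\otimes_{\tau}\bC$.
We say that $E$ is {\it of Shimura type} if, on a finite \'etale cover
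of $X$, it is the pull-back of such a local system by a dominant
morphism to $\Gamma\backslash D$.

\medskip\noindent
{\bf Theorem~1.}
{\it Every invariant rational function on $X$ is constant if and only
if $E$ is of Shimura type.}

\medskip
A correspondence of curves $f:Z\to X$, $g:Z\to Y$ is said to have
{\it no core} if $f^*\bC(X)\cap g^*\bC(Y)=\bC$, see [18].

\medskip\noindent
{\bf Corollary.}
{\it Let $V,V'$ be local systems on $X,Y$ with $f^*V\simeq g^*V'$ for
a possibly ramified correspondence of curves with no core.
If the identity component of the algebraic monodromy group of $V$ is
semisimple, then its simple factors are of type $A_1$, and $V$ is of
geometric origin.}

\medskip
On a curve we can allow irregular singularities.
Symmetries and invariant functions of a connection are defined as
above, using isomorphisms of algebraic connections.

\medskip\noindent
{\bf Theorem~2.}
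{\it Let $E$ be the adjoint bundle of an algebraic $G$-connection with
differential Galois group $G$ on a smooth curve.
If every invariant rational function is constant, then $E$ has regular
singularities, $G=PGL_2$, and the local system of $E$ is of Shimura
type.}

\medskip
Now let $R\in\bC(y)$, and consider the Schwarzian equation
$$\{y,t\}+R(y)\,(y')^2=0,\qquad
\{y,t\}:=(y''/y')'-(y''/y')^2/2.\leqno(0.1)$$
An irreducible polynomial $P\in\bC[Y_1,Y_2]$, taken up to a scalar, is
a {\it modular equation} of (0.1) if $P(y_1(t),y_2(t))=0$ for two
nonconstant local solutions $y_1,y_2$.

\medskip\noindent
{\bf Theorem~3.}
{\it Assume that $d^2u/dy^2+Ru/2=0$ has no nonzero Liouvillian
solution, i.e. that its differential Galois group is $SL_2$.
Then {\rm(0.1)} has infinitely many modular equations if and only if
a nonconstant solution $y(t)$ is algebraic over $\bC(j(\gamma t))$,
where $j$ is a nonconstant automorphic function of an arithmetic
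Fuchsian group and $\gamma\in PGL_2(\bC)$.}

\medskip
The model-theoretic form of this result is given in (5.4).
We make no claim about strongly minimal sets which are not Schwarzian.

The proofs rest on the following observation.
If the symmetries permute finitely many nonzero $1$-forms which come
from a commutative algebraic group, then a subgroup of finite index
acts by translations on a smallest such group.
If $E$ is defined over the algebraic closure of the function field of
this group and the translations are dense, the sum of the conjugates
of $E$ descends to the group and has no singularities there.
This is incompatible with simple monodromy.
A related use of generalized Jacobians for $1$-forms on curves is due
to Hrushovski and Itai [16].
The $1$-forms are supplied by harmonic maps.
The general plan, in which a representation either factors through an
Albanese map or underlies an integral variation of Hodge structure,
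comes from [8], [15], [26], [28], see also [6].
The last step is a standard argument on the stabilizer of a period
image, and Baldi and Ullmo [2] have already used Hodge theory to
reprove Margulis' criterion for ball quotients.

Section 1 deals with invariant $1$-forms and translations.
In Section 2 we show that the monodromy is integral, and in Section 3
that it underlies a variation of Hodge structure.
Theorem~1 and the Corollary are proved in Section 4, and Theorems~2
and 3 in Section 5.

\bigskip\bigskip
\centerline{\bf 1. Symmetries and invariant 1-forms}

\bigskip\noindent
{\bf 1.1.~Definition.}
Let $L$ be an algebraically closed extension of $\bC$ of finite
transcendence degree.
A {\it model} of $L$ is a smooth connected quasi-projective variety
$U$ with a $\bC$-embedding $\bC(U)\to L$ over which $L$ is algebraic.
Any two models receive \'etale morphisms from a third one, compatible
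with the embeddings.
A {\it local system over} $L$ is a local system on some model, and
a morphism between two of them is a morphism between their pull-backs
to some common model.
The group $\Aut(L/\bC)$ acts on the models by changing the embedding,
and hence on the isomorphism classes of local systems over $L$.
It acts on $\Omega^1_{L/\bC}$ in a compatible way.

A local system $E$ of simple Lie algebras with fiber $\fg$ is called
a {\it simple system} if the Zariski closure of its monodromy group
contains $G=\Aut(\fg)^0$.
This does not depend on the model, since an \'etale morphism induces
a homomorphism of fundamental groups whose image has finite index.
Isomorphisms of simple systems are required to preserve the bracket.
We denote by
$$S(E)\subset\Aut(L/\bC)$$
the stabilizer of the isomorphism class of $E$.

\medskip\noindent
{\bf 1.2.~Remarks.} (i)
Let $X,E$ be as in the Introduction, and $L$ an algebraic closure of
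$K=\bC(X)$.
An element $\sigma\in S(E)$ gives a symmetry $(Z,f,g)$, where $Z$ is
a model, $f^*$ is the inclusion of $K$, and $g^*=\sigma|_K$.
Every symmetry is obtained in this way, because $g^*$ extends to an
automorphism of $L$.
As $S(E)$ contains $\Gal(L/K)$, the field of invariant functions is
the fixed field $L^{S(E)}$.

\medskip
(ii)
If $L^S=\bC$ for a subgroup $S$, then any element of $L$ with finite
$S$-orbit is constant.
In particular $L^{S_0}=\bC$ for any subgroup $S_0\subset S$ of finite
index.

\medskip
(iii)
A simple system has no nontrivial automorphism over $L$.
Indeed, an automorphism is a scalar by Schur's lemma, and it preserves
the bracket.
The same holds for a direct sum of pairwise nonisomorphic simple
systems.
Hence, if two local systems of Lie algebras on a model $U$ become
isomorphic over $L$ to the same such sum, they are isomorphic on $U$.
In fact the isomorphism is unique, so it descends from a Galois cover
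to a dense open subvariety of $U$, and then it extends to $U$.

\medskip
(iv)
Assume $E=E_F\otimes_F\bC$, where $E_F$ is a local system of Lie
algebras over a subfield $F\subset\bC$.
For a symmetry $(Z,f,g)$, the flat linear maps $f^*E_F\to g^*E_F$ form
an $F$-vector space of dimension $1$.
So the isomorphism $f^*E\simeq g^*E$ is $c$ times a map defined over
$F$, and the compatibility with the bracket gives $c\in F$.
Therefore $S(E)$ fixes the class of $E_F\otimes_{\tau}k$ for any field
embedding $\tau:F\to k$.

\medskip
(v)
Let $L'\subset L$ be an algebraically closed subfield containing
$\bC$.
Two simple systems over $L'$ which are isomorphic over $L$ are
isomorphic over $L'$.
Indeed, if $U\to V$ is a morphism from a model of $L$ to a model of
$L'$, we may replace $\bC(V)$ by its algebraic closure in $\bC(U)$.
After shrinking, $U\to V$ is then a topological fibration with
connected fibers, and $\pi_1(U)\to\pi_1(V)$ is surjective.

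\medskip\noindent
{\bf 1.3.~Definition.}
A finite set $\Omega\subset\Omega^1_{L/\bC}$ is {\it of Albanese type}
if there are a connected commutative algebraic group $A$ over $\bC$
and a point $a\in A(L)$ such that each element of $\Omega$ is of the
form $a^*\eta$, with $\eta$ a translation invariant $1$-form on $A$.
We then say that $(A,a)$ {\it represents} $\Omega$.

This condition holds if the forms have logarithmic poles on a normal
crossing compactification of some model, by using the quasi-Albanese
map [17].
If $L$ has transcendence degree $1$, it holds for every finite set, by
using a generalized Jacobian, see [24], Ch.~V.

\medskip\noindent
{\bf 1.4.~Proposition.}
{\it Let $S\subset\Aut(L/\bC)$ be a subgroup with $L^S=\bC$.
Let $\Omega$ be an $S$-stable finite set of Albanese type which
contains a nonzero form, and let $S_0\subset S$ be the subgroup fixing
each element of $\Omega$.
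Choose a pair $(A,a)$ representing $\Omega$ with $\dim A$ minimal.
Then $\dim A>0$, the point $a$ lies over the generic point of $A$, and
$$\sigma(a)=a+c(\sigma)\quad\text{for}\,\,\,\sigma\in S_0,
\leqno(1.4.1)$$
where $c:S_0\to A(\bC)$ is a homomorphism with Zariski dense image.}

\medskip\noindent
{\it Proof.}
Write $\Omega=\{a^*\eta_i\}$.
We have $\dim A>0$ since one of these forms is nonzero.
For $\sigma\in S_0$, put $b=\sigma(a)-a\in A(L)$.
Since $A$ is commutative,
$$b^*\eta_i=\sigma(a^*\eta_i)-a^*\eta_i=0.$$
So the $\eta_i$ vanish on the closure $B_0\subset A$ of the image of
$b$.
Take $b_0\in B_0(\bC)$, and let $B$ be the connected algebraic
subgroup generated by $B_0-b_0$.
The sum morphism $(B_0-b_0)^m\to B$ is dominant for large $m$, and
hence $\eta_i|_B=0$.
The $\eta_i$ then come from $A/B$, and the minimality of $\dim A$
implies $B=0$.
Thus $b$ is a constant $c(\sigma)$, and $c$ is clearly a homomorphism.

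Let $T$ be the Zariski closure of $c(S_0)$.
The image of $a$ in $(A/T)(L)$ is fixed by $S_0$, and is therefore
constant by (1.2)(ii).
So $a-a_0\in T^0(L)$ for some $a_0\in A(\bC)$, and $(T^0,a-a_0)$
represents $\Omega$.
This gives $T=A$ by minimality.
Finally, the images of $a$ and $\sigma(a)$ have the same closure in
$A$.
This closure is thus stable by the translations $c(\sigma)$, and must
be $A$.

\medskip\noindent
{\bf 1.5.~Proposition.}
{\it In the situation of {\rm(1.4)}, let $L_A$ be the algebraic
closure in $L$ of the field $\bC(A)$, embedded by $a$.
Let $E$ be a simple system over $L_A$ whose class over $L$ is fixed by
$S_0$.
Then there is a local system $\cE$ on the whole of $A$, isomorphic to
its translates by $c(S_0)$, whose pull-back to $L_A$ is a direct sum
of simple systems, one of which is $E$.

If $L$ has transcendence degree $1$, the same holds for algebraic
connections, where the monodromy group is replaced by the differential
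Galois group in the definition of a simple system.}

\medskip\noindent
{\it Proof.}
The class of $E$ has finitely many conjugates $E_1,\dots,E_m$ under
$\Gal(L_A/\bC(A))$, since $E$ is defined on a model.
Put $\cE=\bigoplus_iE_i$.
Choose a model $V$ of $L_A$ on which $\cE$ is defined, and which is
a finite \'etale Galois cover of an open subvariety $A^{\circ}$ of
$A$.
By (1.2)(iii) there is a unique isomorphism $\gamma^*\cE\simeq\cE$ on
$V$ for each $\gamma\in\Gal(V/A^{\circ})$.
The cocycle condition follows from uniqueness, and $\cE$ descends to
$A^{\circ}$.

By (1.4.1), an element $\sigma\in S_0$ preserves $L_A$ and induces the
translation by $c(\sigma)$ on $\bC(A)$.
It normalizes $\Gal(L_A/\bC(A))$, and it fixes the class of $E$ over
$L_A$ by (1.2)(v).
So it permutes the $E_i$.
Using (1.2)(iii) again, we see that $\cE$ is isomorphic to its
translate by $c(\sigma)$ on a dense open subvariety.

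An extension of $\cE$ to a larger open subvariety of $A$ is unique if
it exists.
Hence there is a largest open subvariety to which $\cE$ extends.
Its complement is a proper closed subset stable by the Zariski dense
group $c(S_0)$, and is therefore empty.

For connections on a curve we have $L_A=L$, and the argument is the
same, where an extension means an extension as a vector bundle with
a connection having no pole.

\medskip\noindent
{\bf 1.6.~Corollary.}
{\it In the situation of {\rm(1.4)}, a simple system over $L$ whose
class is fixed by $S_0$ cannot come from $L_A$.}

\medskip\noindent
{\it Proof.}
Otherwise (1.5) would give a local system on $A$ with noncommutative
monodromy, whereas $\pi_1(A)$ is commutative.

\bigskip\bigskip
\centerline{\bf 2. Integrality of the monodromy}

\bigskip\noindent
{\bf 2.1.~Harmonic maps to buildings.}
We use the following extension of the theory of Gromov and Schoen [15]
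to quasi-projective varieties.
See [4] for the existence, the functoriality and the logarithmic
poles, and [12] for the independence of the choice of the map
(see also [6]).

Let $k$ be a finite extension of $\bQ_p$, and $G_k$ a split semisimple
group over $k$.
Let $U$ be a smooth connected quasi-projective variety, and
$\rho:\pi_1(U)\to G_k(k)$ a representation with Zariski dense image.
Then there is a $\rho$-equivariant locally Lipschitz pluriharmonic map
$u$ of logarithmic energy growth from the universal cover of $U$ to
the Bruhat-Tits building of $G_k$.
These properties of $u$ are preserved by pull-back under morphisms of
smooth quasi-projective varieties.
Outside a closed set of measure zero, $u$ locally takes values in an
apartment.
The forms $\partial(\alpha\circ u)$, where $\alpha$ runs over the
roots, are the branches of a multivalued algebraic $1$-form with
logarithmic poles, and this multivalued form depends only on $\rho$.

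If $U$ is a model of $L$, the branches give a finite set
$\Omega(\rho)\subset\Omega^1_{L/\bC}$ of Albanese type.
By functoriality and uniqueness, it is unchanged when we pass to
another model.
It is also unchanged when $\rho$ is composed with a $k$-automorphism
of $G_k$, because such an automorphism acts on the building by an
isometry respecting the apartments and the roots.
We also have the following.

\medskip\noindent
(2.1.1)\, Let $U\to V$ be a smooth morphism which is a topological
fibration with connected fiber $\Phi$, where $V$ may be a point.
If the forms in $\Omega(\rho)$ vanish along the fibers, then
$\rho(\pi_1(\Phi))$ is bounded.

\medskip\noindent
Indeed, the derivative of the locally Lipschitz map $u$ along the
fibers vanishes almost everywhere.
So $u$ is constant on each connected component of the inverse image of
a fiber, and $\rho(\pi_1(\Phi))$ fixes a point of the building.

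\medskip\noindent
{\bf 2.2.~Lemma.}
{\it Assume $G_k$ is adjoint and absolutely simple.
Let $\Delta\subset G_k(k)$ be Zariski dense and unbounded.
Then any bounded normal subgroup $N$ of $\Delta$ is trivial.}

\medskip\noindent
{\it Proof.}
If $N\ne 1$, its Zariski closure is a nontrivial normal subgroup, so
it is $G_k$.
By Burnside's theorem $N$ spans $\End(\fg_k)$, where $\fg_k$ is the
Lie algebra.
As $N$ is bounded, its $\cO_k$-span is a lattice in $\End(\fg_k)$.
This lattice is stable under conjugation by $\Delta$.
Since $G_k\to GL(\End(\fg_k))$ is a closed immersion, $\Delta$ is
bounded, a contradiction.

\medskip\noindent
{\bf 2.3.~Proposition.}
{\it Let $X,E,\rho$ be as in the Introduction, and assume
$L^{S(E)}=\bC$.
Then the trace of $\rho(\gamma)$ on $\fg$ is an algebraic integer for
every $\gamma\in\pi_1(X)$.}

\medskip\noindent
{\it Proof.}
Give $G$ its split $\bQ$-structure.
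Since $\pi_1(X)$ is finitely generated, $\rho$ takes values in $G(F)$
for a finitely generated field $F\subset\bC$.
Suppose that some trace $x\in F$ is not an algebraic integer.
Then $F$ has an embedding into a finite extension $k$ of some $\bQ_p$
with $|x|>1$.
Indeed, this is clear for $\bQ(x)$, whether $x$ is algebraic or
transcendental, and the embedding extends to $F$ because $\bQ_p$ has
infinite transcendence degree over $\bQ$.
The resulting representation $\rho_k$ into $G(k)$ is Zariski dense and
unbounded, and it remains so on every model.

By (2.1) and (1.2)(iv), the set $\Omega=\Omega(\rho_k)$ is stable by
$S(E)$.
It contains a nonzero form by (2.1.1) with $V$ a point.
Take $(A,a)$ as in (1.4).
Choose a model $U$ of $L$ on which $E$, $a$ and the forms in $\Omega$
are defined.
After shrinking, $a$ factors as
$$U\to V\to A,$$
where $V$ is a model of $L_A$, and $U\to V$ is smooth and is a
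topological fibration with connected fiber $\Phi$.
The forms in $\Omega$ come from $A$, so $\rho_k(\pi_1(\Phi))$ is
bounded by (2.1.1).
It is normal in $\rho_k(\pi_1(U))$, and hence trivial by (2.2).
So $\rho|_{\pi_1(U)}$ factors through $\pi_1(V)$, and $E$ comes from
$L_A$.
This contradicts (1.6).

\bigskip\bigskip
\centerline{\bf 3. Variations of Hodge structure}

\bigskip\noindent
{\bf 3.1.~Tame harmonic bundles.}
A Hermitian metric $h$ on a flat bundle $(E,\nabla)$ over $X$ gives
a decomposition $\nabla=\nabla^u+\theta+\theta^*$, where $\nabla^u$ is
unitary and $\theta$ has type $(1,0)$.
If $h$ is pluriharmonic, then
$$\nabla_t=\nabla^u+t\theta+\overline{t}\theta^*\quad(|t|=1)
\leqno(3.1.1)$$
is flat, and $h$ is pluriharmonic for $\nabla_t$ with Higgs field
$t\theta$.
The metric is {\it tame} if the eigenvalues of $\theta$ have at most
logarithmic poles on a normal crossing compactification, and
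{\it pure imaginary} if moreover their residues are purely imaginary.

By a theorem of Jost-Zuo and T.~Mochizuki, a semisimple local system
has a tame pure imaginary pluriharmonic metric, which is unique up to
a flat automorphism, see [21], Part~5.
These metrics are stable by pull-backs, duals and tensor products.
So $\nabla^u,\theta,\theta^*$ depend only on the local system, they
are compatible with pull-backs, and they commute with flat morphisms.

For a tame pluriharmonic metric, let $\alpha_1,\dots,\alpha_r$ be the
residues of the eigenvalues of $\theta$ along a boundary component.
Then the eigenvalues of the local monodromy of $\nabla_t$ around this
component have absolute values
$$\exp(4\pi\operatorname{Im}(t\alpha_j)),\leqno(3.1.2)$$
up to a sign in the exponent fixed by the orientation, see [25].

\medskip\noindent
{\bf 3.2.~Proposition.}
{\it Under the assumption of {\rm(2.3)}, $E$ underlies a polarized
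complex variation of Hodge structure.}

\medskip\noindent
{\it Proof.}
We adapt Simpson's argument for rigid local systems [26].
Take the metric $h$ of (3.1), and let $E_t$ be the local system
defined by $\nabla_t$.
The bracket $E\otimes E\to E$ and the isomorphisms $f^*E\simeq g^*E$
given by the symmetries commute with $\nabla^u,\theta,\theta^*$.
So $E_t$ is a local system of Lie algebras whose class is fixed by
$S(E)$.
Its monodromy $\rho_t$ depends continuously on $t$, and hence takes
values in $G$.

For $t$ near $1$, the image of $\rho_t$ is Zariski dense.
Indeed, a subgroup of $G$ acting irreducibly on $\fg$ is finite or
dense.
By Jordan's theorem, a finite subgroup cannot act irreducibly on
a fixed irreducible representation of $G$ of sufficiently large
dimension.
The claim follows since irreducibility is an open condition.

By (2.3) the traces of $\rho_t$ are algebraic integers for $t$ near
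$1$.
Being continuous, they are independent of $t$ there.
So $E_t\simeq E$ as local systems of vector spaces.
By (3.1.2) the sum
$$\textstyle\sum_j(\operatorname{Im}(t\alpha_j))^2=
(\operatorname{Re}t)^2\sum_j|\alpha_j|^2$$
is constant near $t=1$, and hence all the $\alpha_j$ vanish.
Thus $h$ is pure imaginary also for $\nabla_t$.

Fix $t$ near $1$ which is not a root of unity, and an isomorphism
$v:(E,\nabla)\to(E,\nabla_t)$.
By the uniqueness of the metric, we may rescale $v$ so that it is
unitary.
Then $v$ commutes with $\nabla^u$, and $v\theta=t\theta v$.
So the eigenvalues of $v$ are constant, and by irreducibility they
lie in a single coset $\lambda t^{\bZ}$.
Let $E^p$ be the eigenbundle with eigenvalue $\lambda t^{-p}$.
The $E^p$ are orthogonal and $\nabla^u$-parallel, and $\theta$ maps
$E^p$ to $E^{p-1}\otimes\Omega^1_X$.
This is a variation of Hodge structure, polarized by
$\sum_p(-1)^ph|_{E^p}$.

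\medskip\noindent
{\bf 3.3.~Rational structure.}
We keep the assumption of (2.3).
Let $F$ be the field generated by the traces of $\rho$ on $\fg$.
It is contained in a finitely generated field and is algebraic by
(2.3), so it is a number field.
By Vinberg's theorem [27], the Lie algebra $\fg$ has an $F$-form
$\fg_F$ which is stable by $\Gamma:=\rho(\pi_1(X))$.
Put
$$\bfG=\Res_{F/\bQ}\Aut(\fg_F)^0,\quad\text{so that}\quad
\Gamma\subset\bfG(\bQ).$$

The group $\Gamma$ is Zariski dense in $\bfG$.
Indeed, $\bfG_{\bC}$ is a product of simple adjoint groups indexed by
the embeddings $\tau:F\to\bC$, and the closure of $\Gamma$ maps onto
each factor.
If the closure were a proper subgroup, Goursat's lemma would show that
two different embeddings agree on all the traces, which is impossible.

Moreover $\Gamma$ preserves a lattice in $\fg_F$.
In fact, the $\cO_F$-algebra generated by $\Gamma$ spans
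$\End_F(\fg_F)$ and has integral traces, so it is a finite
$\cO_F$-module by the nondegeneracy of the trace form.

Let $E_{\bQ}$ be the local system with fiber $\fg_F$, viewed as
a $\bQ$-vector space, and let $\kappa$ be the Killing form of $\fg_F$.

\medskip\noindent
{\bf 3.4.~Proposition.}
{\it The field $F$ is totally real, and $E_{\bQ}$ underlies a unique
polarizable variation of Hodge structure of weight $0$ for which the
bracket and the action of $F$ are morphisms.
It is polarized by $-\Tr_{F/\bQ}\kappa$.
Every symmetry $(Z,f,g)$ gives an $F$-linear isomorphism
$f^*E_{\bQ}\simeq g^*E_{\bQ}$ which preserves the bracket and the
Hodge structure.}

\medskip\noindent
{\it Proof.}
Let $E_{\tau}$ be the local system with fiber
$\fg_F\otimes_{\tau}\bC$.
By (1.2)(iv) we can apply (3.2) to each $E_{\tau}$.
Since $E_{\tau}$ is irreducible, the Hodge grading is unique up to
a shift by the theorem of the fixed part, see [11].
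By the same theorem the bracket is homogeneous, because
$\Hom_G(\bigwedge^2\fg,\fg)$ has dimension $1$.
There is exactly one shift for which it has degree $0$, and we choose
this one.

The polarization and the Killing form show that $E_{\tau}$ is
isomorphic to its complex conjugate.
So its traces are real, and $\tau(F)\subset\bR$.
By the uniqueness of the normalized grading, the conjugation with
respect to $\fg_{\tau}:=\fg_F\otimes_{\tau}\bR$ exchanges $E_{\tau}^p$
and $E_{\tau}^{-p}$.

By Schur's lemma, the polarization is $r\kappa(x,\overline{y})$ with
$r\in\bR^*$.
We show $r<0$.
The grading of a fiber is defined by $\operatorname{ad}(x_0)$ for an
element $x_0$ of degree $0$ with $\overline{x_0}=-x_0$.
If $x_0\ne 0$, then $\kappa(x_0,\overline{x_0})=-\kappa(x_0,x_0)<0$.
If $x_0=0$, then $\kappa$ is definite on $\fg_{\tau}$, and hence
negative definite.
In both cases $r<0$.
Taking the sum over $\tau$, we get the required polarized variation.
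The last assertion follows from (1.2)(iv) and the uniqueness of the
normalized grading on $Z$.

\bigskip\bigskip
\centerline{\bf 4. Image of the period map}

\bigskip\noindent
{\bf 4.1.}
We keep the notation and the assumption of (3.3).
Replacing $X$ by a finite \'etale cover, which does not change $S(E)$,
we may assume that $\Gamma$ is neat and lies in the identity component
$\bfG(\bR)^+=\prod_{\tau}G_{\tau}$.
It is still Zariski dense in $\bfG$.
Let $D=\prod_{\tau}D_{\tau}$ be the $\bfG(\bR)^+$-orbit of the Hodge
structure of a fiber.
It is a closed submanifold of the period domain, and we give it the
invariant Hermitian metric defined by the polarization.
We have the horizontal holomorphic period map
$$\varphi:\tX\to D,$$
where $\tX$ is the universal cover of $X$.
It is nonconstant, because $\Gamma$ is infinite and discrete and the
stabilizers of points of $D$ are compact.

By a theorem of Griffiths ([14], Section~9), $X\to\Gamma\backslash D$
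extends to a proper map on a partial compactification of $X$, and the
image of this extension is a closed analytic subvariety of finite
volume.
Let $W\subset D$ be its inverse image.
It is the image of a connected manifold by a proper map, since
$\Gamma$ is the monodromy group.
So $W$ is a closed irreducible horizontal analytic subvariety, the
image under $\varphi$ of a nonempty open set contains a nonempty open
subset of $W$, and
$$\operatorname{vol}(\Gamma\backslash W)<\infty.\leqno(4.1.1)$$

By [1], the period map to an arithmetic quotient of the period domain
is the composition of a dominant morphism of algebraic varieties
$X\to Y$ with a closed analytic immersion of $Y$.
Taking a nonconstant rational function on $Y$, we get a nonconstant
$\psi\in\bC(X)$ and a $\Gamma$-invariant meromorphic function
$\psi_W$ on $W$ such that
$$\psi=\psi_W\circ\varphi\quad\text{on}\,\,\,\tX.\leqno(4.1.2)$$

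Let $H$ be the subgroup of $\prod_{\tau}\Aut(\fg_{\tau})$ preserving
$D$ and $W$.
It is a closed subgroup containing $\Gamma$, and it acts properly on
$D$ by holomorphic isometries.

\medskip\noindent
{\bf 4.2.~Lemma.}
{\it Let $(Z,f,g)$ be a symmetry, and $\tf,\tg:\tZ\to\tX$ liftings to
the universal covers.
Then there is $\alpha\in H$ such that}
$$\varphi\circ\tg=\alpha\circ\varphi\circ\tf.\leqno(4.2.1)$$

\medskip\noindent
{\it Proof.}
The isomorphism in (3.4) is given on $\tZ$ by an element
$\alpha\in\Aut(\fg_F)$ satisfying (4.2.1).
It normalizes $\bfG(\bR)^+$ and sends a point of $D$ into $D$, so it
preserves $D$.
As $\tg$ is an open map, (4.2.1) shows that $\alpha W$ contains
a nonempty open subset of $W$.
These two varieties are irreducible of the same dimension, and hence
coincide.

\medskip\noindent
{\bf 4.3.~Proof of Theorem~1.}
Assume first $L^{S(E)}=\bC$.
The Lie algebra of $H$ is stable by the Zariski dense group $\Gamma$,
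and is therefore an ideal $\bigoplus_{\tau\in I}\fg_{\tau}$ for some
set $I$ of embeddings.
Let $G_I,D_I$ be the products of the $G_{\tau},D_{\tau}$ over
$\tau\in I$, and $G',D'$ the products over the other embeddings.
Since $G_I\subset H$, we have
$$W=D_I\times W'\quad\text{with}\quad W'\subset D'.\leqno(4.3.1)$$

We show that $D_I$ is not a point.
Otherwise the identity component of $H$ acts trivially, and the image
$\oH$ of $H$ in the automorphism group of $W$ acts properly
discontinuously.
Then some nonempty open subset $B$ of $W$ has pairwise disjoint
$\oH$-translates, and
$$[\oH:\Gamma]\operatorname{vol}(B)\le
\operatorname{vol}(\Gamma\backslash W).$$
So $\Gamma$ has finite index in $\oH$ by (4.1.1).
Hence there are only finitely many meromorphic functions on $\tX$ of
the form $\psi_W\circ\alpha\circ\varphi$ with $\alpha\in H$.
Let $\sigma\in S(E)$, with associated symmetry $(Z,f,g)$.
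By (4.1.2) and (4.2.1) we have on $\tZ$
$$\sigma(\psi)=g^*\psi=(\psi_W\circ\alpha\circ\varphi)\circ\tf.$$
So the minimal polynomial of $\sigma(\psi)$ over $\bC(X)$ is that of
one of these finitely many functions.
Thus the $S(E)$-orbit of $\psi$ is finite, contradicting (1.2)(ii).

By (4.3.1), $D_I$ is horizontal.
This means that for $\tau\in I$ the Hodge structure on $\fg_{\tau}$
has only the types $(-1,1),(0,0),(1,-1)$.
So $D_I$ is the symmetric space of $G_I$, and it is a bounded
symmetric domain of positive dimension.
In particular it has infinite volume.

We next show that $I$ contains every embedding.
We have $H\cap\bfG(\bR)^+=G_I\times H'$, where $H'$ is discrete in
$G'$ by the definition of $I$.
If some embedding is not in $I$, the projection $\Gamma\to H'$ is
injective, because $\bfG(\bQ)$ injects into each factor of
$\bfG(\bR)$.
As $\Gamma$ is torsion-free, it then acts freely and properly
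discontinuously on $D'$.
Take a nonempty open subset $B'\subset W'$ with pairwise disjoint
$\Gamma$-translates.
Then $D_I\times B'$ injects into $\Gamma\backslash W$ and has infinite
volume, contradicting (4.1.1).

Thus $W=D$ is the Hermitian symmetric space of $\bfG(\bR)$, and
$\Gamma$ is a lattice by (4.1.1).
It is contained in an arithmetic group by (3.3), and is therefore
arithmetic.
The map $X\to\Gamma\backslash D$ is algebraic by Borel's theorem [5],
and it is dominant since $W=D$.
So $E$ is of Shimura type.

Conversely, assume that $E$ is of Shimura type, and let $L'$ be the
algebraic closure of $K'=\bC(\Gamma\backslash D)$ in $L$.
Then $S(E)$ contains $\Aut(L/K')$, so $L^{S(E)}\subset K'$.
The Hecke correspondence of any $\alpha\in\bfG(\bQ)^+$ preserves the
local system on $\Gamma\backslash D$.
It is induced by an automorphism of $L'$, and any extension of this
automorphism to $L$ lies in $S(E)$.
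So an element of $L^{S(E)}$ is a meromorphic function on $D$ which is
invariant by $\bfG(\bQ)^+$.
It is constant, since this group is dense in $\bfG(\bR)^+$.
Theorem~1 is proved.

\medskip\noindent
{\bf 4.4.~Proof of the Corollary.}
Let $L$ be an algebraic closure of $\bC(Z)$, and $S$ the group
generated by $\Gal(L/\bC(X))$ and $\Gal(L/\bC(Y))$.
It fixes the class of $V$, and $L^S=\bC$ because there is no core.
Let $M$ be the identity component of the algebraic monodromy group.
Its Lie algebra gives a local subsystem of $\End(V)$, which over $L$
is a direct sum of simple systems $E_1,\dots,E_m$.
A subgroup of finite index of $S$ fixes the class of each $E_i$.
By (1.2)(ii) and Theorem~1, each $E_i$ is of Shimura type.
The corresponding quotient $\Gamma\backslash D$ is dominated by
a curve, so it is a Shimura curve attached to a quaternion algebra.
Hence $M$ is a quotient of $(SL_2)^m$ by a finite central subgroup.

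On a suitable model, the monodromy of $E_i$ lifts to the units of norm
one in the quaternion algebra.
This gives a local system $V_i$ of rank $2$, which on a suitable model
is a direct factor of the first cohomology of an abelian scheme, see
[10], Section~6.
The monodromy of $V$ agrees with the image of that of
$(V_1,\dots,V_m)$ up to a homomorphism into the finite center of $M$,
and this homomorphism is trivial on a further finite cover.
There $V$ is a sum of direct factors of tensor products of the $V_i$.
Taking the direct image, we see that on a dense open subset of $X$ it
is a direct factor of the cohomology of a smooth projective family.

\bigskip\bigskip
\centerline{\bf 5. Differential equations on curves}

\bigskip\noindent
{\bf 5.1.~Wild harmonic bundles.}
Let $E$ be an irreducible algebraic connection on a smooth curve.
By the work of Sabbah, Biquard-Boalch and T.~Mochizuki (see [22],
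Ch.~16), $E$ has a harmonic metric, unique up to a scalar, with the
following properties.
The eigenvalues of the Higgs field are multivalued meromorphic
$1$-forms on the compactified curve, their residues are purely
imaginary, and the holomorphic sections of moderate growth define the
given meromorphic structure of $E$.
These properties are preserved by finite pull-backs and by restriction
to dense open subsets.
If the eigenvalues have only logarithmic poles, the metric is tame,
and $E$ has regular singularities by [25].

\medskip\noindent
{\bf 5.2.~Proof of Theorem~2.}
Let $S\subset\Aut(L/\bC)$ be the stabilizer of the class of the
connection $E$, so that $L^S=\bC$.
The connection is irreducible on every model.
By (5.1), the eigenvalues of its Higgs field form an $S$-stable finite
set $\Omega\subset\Omega^1_{L/\bC}$.

Suppose that $E$ is irregular.
Then some element of $\Omega$ has a pole of order $>1$ on a complete
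model.
Take $(A,a)$ as in (1.4).
Since $a$ is generic, $\dim A=1$.
The pull-back of an invariant form on an elliptic curve or on $\bG_m$
is logarithmic, so $A=\bG_a$.
By (1.5) there is a connection $\cE$ on the affine line, with no pole
at a finite point, which is isomorphic to its translate by some
$c\ne 0$.
Over $L$ it is a sum of irreducible connections of rank
$\dim\fg\ge 3$.

Let $z$ be the coordinate on the line.
The formal exponents of $\cE$ at infinity form a finite set of Puiseux
series $q(z)$, taken modulo terms of degree $\le 0$.
Translation by $c$ permutes them, so translation by some multiple
$c'\ne 0$ of $c$ fixes each of them.
If $q$ has degree $s>1$, then $q(z+c')-q(z)$ has degree $s-1>0$, which
is impossible.
So all the exponents have degree $\le 1$.

Let $N$ be an irreducible subconnection of $\cE$.
It has rank $n\ge 3$.
If $q_1,\dots,q_n$ are its exponents counted with multiplicity, the
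irregularity of $\End(N)$ at infinity is the sum of the positive
degrees of the $q_i-q_j$ for $i\ne j$, and is at most $n^2-n$.
The index formula for de Rham cohomology ([9], II.6) then gives
$$\chi(\bA^1,\End(N))=n^2-\Irr_{\infty}(\End(N))\ge n.$$
But the left-hand side is at most $\dim H^0(\bA^1,\End(N))=1$,
a contradiction.

So $E$ has regular singularities.
Its monodromy is then Zariski dense in $G$ by Schlesinger's theorem,
and Theorem~1 applies.
As $\Gamma\backslash D$ is dominated by a curve, $D$ is a disk and
$G=PGL_2$.

\medskip\noindent
{\bf 5.3.~Proof of Theorem~3.}
Let $L$ be an algebraic closure of $\bC(y)$.
Equation (0.1) is equivalent to $\{t,y\}=R(y)$.
For $x\in L\setminus\bC$, put
$$R_x=\{y,x\}+R(y)(dy/dx)^2\in L.$$
This is $\{t,x\}$ by the chain rule for the Schwarzian derivative, and
the collection $(R_x)$ is a projective connection over $L$.
Let $S$ be its stabilizer, i.e. the group of $\sigma\in\Aut(L/\bC)$
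such that $\sigma(R_x)=R_{\sigma(x)}$ for all $x$.
By the chain rule it is enough to require this for $x=y$, and the
condition then says that $\sigma(y)$ is again a solution of (0.1).
So the modular equations are the minimal polynomials over $\bC(y)$ of
the elements of the orbit $Sy$.
This orbit is finite if and only if $y$ is algebraic over $L^S$.
Hence there are infinitely many modular equations if and only if
$$L^S=\bC.\leqno(5.3.1)$$

Assume (5.3.1).
Let $E$ be the connection defined by
$$d^3v/dy^3+2R\,dv/dy+(dR/dy)\,v=0.$$
It is the symmetric square of the equation in Theorem~3, and has
differential Galois group $PGL_2$.
Its solutions correspond to the vector fields $v\,\partial_y$ in the
Lie algebra spanned by $\partial_t,t\partial_t,t^2\partial_t$.
So $E$ and its bracket depend only on the projective connection, and
$S$ fixes the class of $E$.
By Theorem~2, $E$ is regular and of Shimura type.

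Let $\varphi$ be the period map of (4.1), with $D$ identified with the
upper half-plane.
The Schwarzian derivatives $R'_x=\{\varphi,x\}$ belong to $L$, and
form the uniformizing projective connection of the Shimura curve
$\Gamma\backslash D$.
It is fixed by $S$ because of (4.2.1), since $H$ acts on $D$ by
M\"obius transformations.
Therefore the quadratic differential
$$Q=(R_x-R'_x)(dx)^2,$$
which is independent of $x$, is fixed by $S$.
If $Q\ne 0$, we can apply (1.4) to $\Omega=\{\pm\sqrt{Q}\}$.
Then $L_A=L$, and the local system of $E$ contradicts (1.6).
So $Q=0$, and locally $\varphi=\gamma t$ for some
$\gamma\in PGL_2(\bC)$.
As $L$ is algebraic over $\bC(j)$ for any nonconstant rational
function $j$ on $\Gamma\backslash D$, the solution $y(t)$ is algebraic
over $\bC(j(\gamma t))$.

Conversely, if $y(t)$ is algebraic over $\bC(j(\gamma t))$, then
$(R_x)$ is the uniformizing projective connection of a Shimura curve
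$\Gamma\backslash D$.
It is fixed by the Galois group of $L$ over the function field of this
curve and by the Hecke correspondences.
So (5.3.1) holds as at the end of (4.3), and Theorem~3 is proved.

\medskip\noindent
{\bf 5.4.~Remark.}
Let $\Sigma$ be the set of solutions of (0.1) in a differentially
closed field containing $\bC$ as constants.
By [3] and [7], $\Sigma$ is strongly minimal exactly under the
assumption of Theorem~3.
In that case it is geometrically trivial, and two solutions which are
interalgebraic over $\bC$ satisfy a polynomial relation over $\bC$
involving no derivatives.
So $\Sigma$ is $\omega$-categorical if and only if (0.1) has finitely
many modular equations.
Combined with these results, Theorem~3 shows that a strongly minimal
Schwarzian equation is $\omega$-categorical unless it is the
uniformizing equation of an arithmetic Fuchsian group, up to an
algebraic change of the dependent variable.

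\bigskip\bigskip
\end{document}
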